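\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cont}{cont}
\newcommand{\R}{\mathbb R}
\newcommand{\cang}{\tilde\angle}

\title[Integral sectional curvature bounds]{Triangle comparison and stability of manifolds with integral sectional curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

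\begin{document}

\begin{abstract}
We prove Toponogov's theorem for $n$-dimensional Riemannian manifolds whose sectional curvature is bounded from below only in an integral sense. More precisely, for $p>\frac n2$ each angle of a geodesic triangle is at least its comparison angle in curvature $K$, up to an error controlled by a power of the normalized $L^p$-norm of the curvature below $K$. Neither a lower volume bound nor an upper curvature bound is needed, and the range of $p$ is sharp for $n\geq3$. It follows that manifolds for which this norm tends to $0$ subconverge to an Alexandrov space of curvature at least $K$. We also extend Gromov's Betti number theorem and Yamaguchi's fibration theorem to integral bounds. Together with a lower volume bound we obtain versions of Perelman's stability theorem, the Grove-Petersen-Wu finiteness theorem and the diameter sphere theorem.
\end{abstract}

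\maketitle
\tableofcontents

\section{Introduction}

Much of the comparison geometry of Ricci curvature survives when the pointwise lower bound is relaxed to an integral one, e.g.\ \cite{Gal,Yang,PW,Aub,TZ,DWZ,Chen}. This article treats the corresponding problem for sectional curvature. Throughout, $M$ is a complete, connected Riemannian manifold without boundary of dimension $n\geq2$, and $p\in(\frac n2,\infty)$ is fixed. Let $\kappa(x)$ be the smallest sectional curvature at $x$. For $K\in\R$ we consider the \emph{integral curvature excess} of a ball,
\[
k_K(x,R):=R^2\left(\fint_{B_R(x)}(\kappa-K)_-^p\,d\vol\right)^{\frac1p},
\]
where $(\kappa-K)_-=\max\{K-\kappa,0\}$. If $M$ is closed, we also set
\[
k_K(M):=(\diam M)^2\left(\fint_M(\kappa-K)_-^p\,d\vol\right)^{\frac1p}.
\]

Ketterer \cite{Ket} showed that limits of manifolds whose Ricci curvature excess tends to $0$ satisfy the curvature-dimension condition of Lott, Sturm and Villani. For uniformly noncollapsed surfaces he concluded, using \cite{LS}, that the limit is an Alexandrov space. The Ricci theory has since been extended to Kato bounds by Carron, Mondello and Tewodrose \cite{CMT1,CMT2}, who obtain $RCD$ limits also in the presence of collapse, and to nonsmooth spaces \cite{BRRT}.

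Much less is known for sectional curvature in dimension $n\geq3$. Petersen, Shteingold and Wei \cite{PSW} estimated the volume of tubes around geodesics for $p>n-1$, and used this to extend Cheeger's lemma and the Grove-Petersen finiteness theorem; see also \cite{Cha}. Gallot \cite{Gal} bounded Betti numbers by the Bochner technique, which needs control of the curvature operator and concerns real coefficients. The classical theorems on lower sectional curvature bounds, however, rest on Toponogov's theorem. This is a statement about \emph{every} triangle, and under an integral bound the curvature can be arbitrarily negative along a given triangle.

Our main result says that the comparison holds nevertheless. We write $|xy|$ for the distance and $\cang_K(z;x,y)$ for the comparison angle at $z$ in curvature $K$. We set $\pi_K=\pi/\sqrt K$ for $K>0$ and $\pi_K=\infty$ otherwise.

\begin{theorem}[Triangle comparison]\label{th:top}
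There exists $\alpha=\alpha(n,p)>0$ with the following property. Let $K\in\R$ and $0<R<\pi_K$. Let $x,y,z\in M$ satisfy $z\notin\{x,y\}$ and $|zx|+|zy|+|xy|\leq2R$. Then the angle $\theta$ between any minimizing geodesics from $z$ to $x$ and from $z$ to $y$ satisfies
\[
\theta\geq\cang_K(z;x,y)-C\,k_K(z,4R)^\alpha,\qquad C=C(n,p,KR^2).
\]
\end{theorem}

The estimate is scale invariant and uniform in the shape of the triangle. For surfaces, angle estimates in terms of integral curvature go back to Alexandrov and Zalgaller \cite{AZ}. We are not aware of an earlier comparison theorem for arbitrary triangles in higher dimensions. Our exponent $\alpha$ is explicit, but we have not tried to optimize it.

Theorem \ref{th:top} yields the sectional curvature counterpart of Ketterer's theorem, in every dimension and without a noncollapsing condition.

\begin{theorem}\label{th:limit}
Let $K\in\R$ and let $(M_i,o_i)$ be pointed $n$-dimensional manifolds with $k_K(o_i,R)\to0$ for every $R>0$. Then $(M_i,o_i)$ subconverges in pointed Gromov-Hausdorff sense to an Alexandrov space of curvature $\geq K$ and dimension $\leq n$.
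\end{theorem}

The next results do not require that the excess tends to $0$. We denote by $\mathcal M(K,D)$ the class of closed $n$-dimensional manifolds with
\[
\diam M\leq D\quad\text{and}\quad k_K(M)\leq\delta,
\]
where $\delta=\delta(n,p,KD^2)>0$ is the constant from Lemma \ref{lem:scale}.

\begin{theorem}[Betti numbers]\label{th:betti}
There exists $C=C(n,p,KD^2)$ such that
\[
\sum_{j=0}^n\dim H_j(M;\mathbb F)\leq C
\]
for every $M\in\mathcal M(K,D)$ and every field $\mathbb F$.
\end{theorem}

For $k_K(M)=0$ this is Gromov's theorem \cite{Gro}. It has no analogue for Ricci curvature \cite{SY}. With a lower bound on the total volume one can control the homeomorphism type, as in the theorems of Grove, Petersen and Wu \cite{GP,GPW} and of Perelman \cite{Per1}.

\begin{theorem}[Finiteness and topological stability]\label{th:stab}
Let $v_0>0$.
\begin{itemize}
\item[(i)] The manifolds $M\in\mathcal M(K,D)$ with $\vol M\geq v_0$ have finitely many homeomorphism types, and finitely many diffeomorphism types if $n\neq4$.
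\item[(ii)] Let $M_i$ be such manifolds with $k_K(M_i)\to0$ that converge in Gromov-Hausdorff sense to $X$. Then $M_i$ is homeomorphic to $X$ for all large $i$.
\end{itemize}
\end{theorem}

For $n\geq3$ all four theorems fail at $p=\frac n2$ (Example \ref{ex:sharp}). By examples of Yang \cite{Yang}, the smallness of the excess in Theorem \ref{th:betti} cannot be replaced by boundedness.

The proof of Theorem \ref{th:top} has three steps. First, we apply the $1$-dimensional estimate of Petersen and Wei to the largest eigenvalue of the Hessian of a distance function instead of its trace. This gives hinge comparison on average over the vertex. Second, we use three hinges with a common, well chosen vertex and eliminate the angles. The resulting midpoint inequality involves only distances. Hence it is insensitive to moving the vertex, and it holds for every geodesic. Third, since $p>\frac n2$, the error in this inequality decays faster than linearly in the length of the geodesic. So the errors can be summed over dyadic scales down to the tangent space, where the true angle appears.

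The topological consequences adapt classical arguments, which we credit where they are used.

\subsection{Applications}
We begin with the infinitesimal structure of limit spaces whose excess does not vanish. These spaces may be collapsed.

\begin{corollary}\label{cor:tangent}
Let $X$ be a Gromov-Hausdorff limit of manifolds in $\mathcal M(K,D)$. At every point of $X$ the tangent cone is unique, and it is a Euclidean cone of nonnegative curvature in the sense of Alexandrov.
\end{corollary}

If the limit is smooth, we obtain a version of Yamaguchi's theorem \cite{Yam}.

\begin{corollary}\label{cor:fib}
Let $M_i\in\mathcal M(K,D)$ converge to a closed Riemannian manifold $N$. Then for large $i$ there are smooth fibre bundles $M_i\to N$ that are $\epsilon_i$-Gromov-Hausdorff approximations with $\epsilon_i\to0$.
\end{corollary}

\begin{remark}\label{rem:large}
Consider closed manifolds with $\diam M\leq D$ that satisfy the uniform noncollapsing condition of \cite{TZ,Ket} and an arbitrary $L^p$-bound:
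\begin{equation}\label{eq:TZ}
\vol B_r(x)\geq\varkappa r^n\quad\forall x\in M,\ r\leq1,\qquad\int_M\kappa_-^p\,d\vol\leq\Lambda.
\end{equation}
For this class Theorems \ref{th:betti} and \ref{th:stab}(i) and both corollaries hold without any smallness assumption, with constants that also depend on $\varkappa$, $\Lambda$ and $D$. The proofs are the same, by Lemma \ref{lem:scale}(ii).
\end{remark}

Finally, we obtain a version of the sphere theorem of Grove and Shiohama \cite{GS}.

\begin{corollary}\label{cor:sphere}
For $\eta,v_0>0$ there exists $\epsilon=\epsilon(n,p,\eta,v_0)>0$ such that every closed $M$ with $k_1(M)\leq\epsilon$, $\diam M\geq\frac\pi2+\eta$ and $\vol M\geq v_0$ is homeomorphic to $\mathbb S^n$.
\end{corollary}

\begin{proof}
Let $M_i$ be counterexamples with $k_1(M_i)\to0$. By Aubry's diameter estimate \cite[Theorem 1.2]{Aub}, $\diam M_i\leq2\pi$ for large $i$. By Theorems \ref{th:limit} and \ref{th:stab} a subsequence converges to an Alexandrov space $X$ of curvature $\geq1$ and diameter $>\frac\pi2$ that is homeomorphic to $M_i$ for large $i$. By Theorem \ref{th:alex}(ii), $X$ is a suspension, so the complement of a pole is contractible. A closed manifold with this property is a homotopy sphere, and hence homeomorphic to $\mathbb S^n$. This is a contradiction.
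\end{proof}

The classical sphere theorem needs no volume bound. Our method does not remove it.

\begin{question}
Can $\epsilon$ in Corollary \ref{cor:sphere} be chosen independently of $v_0$?
\end{question}

\subsection{Plan of the paper}
Section 2 fixes notation and states the results that we quote. In Section 3 we derive the $1$-dimensional estimates, and in Section 4 their consequences for volumes and coverings. In Section 5 we prove Theorem \ref{th:top}. Section 6 treats limit spaces and the sharpness of the exponent. In Section 7 we bound the Betti numbers, and in Section 8 we prove Theorem \ref{th:stab}.

\section{Preliminaries}

\subsection{Model functions}
Fix $K\in\R$. Let $\sn$ solve $u''+Ku=0$ with $u(0)=0$ and $u'(0)=1$. We set $\cs=\sn'$, $\ct=\cs/\sn$ and $\md(t)=\int_0^t\sn$. Then $\cs=1-K\md$ and
\begin{equation}\label{eq:double}
\begin{gathered}
\sn(2h)=2\sn(h)\cs(h),\qquad\cs(2h)=2\cs(h)^2-1,\\
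\md(2h)=2(1+\cs(h))\md(h).
\end{gathered}
\end{equation}
Let $P(x,y,z)=\frac12(|xy|+|yz|+|zx|)$. No side of a triangle is longer than $P$, and $P$ is $1$-Lipschitz in each vertex. Moreover, $P$ does not increase if two vertices are replaced by points on a minimizing geodesic between them. We set
\[
H(a,b,s)=\md(a)\cs(b)+\md(b)-s\sn(a)\sn(b).
\]
For $P(x,y,z)<\pi_K$ and $z\notin\{x,y\}$ the comparison angle is defined by the law of cosines
\begin{equation}\label{eq:cos}
\md|xy|=H\big(|zx|,|zy|,\cos\cang_K(z;x,y)\big).
\end{equation}

\subsection{Polar coordinates}
Let $d_x$ be the distance from $x\in M$. For $\xi$ in the unit sphere $S_x\subset T_xM$ let $\gamma_\xi(t)=\exp_x(t\xi)$, and let $c(\xi)$ be the cut time. The set $\Omega_x=\{\gamma_\xi(t):0<t<c(\xi)\}$ is open and has full measure. We write $d\vol=\omega(t,\xi)\,dt\,d\xi$, where $\omega=0$ for $t\geq c(\xi)$. We set $v(x,r)=\vol B_r(x)$ and, for a Borel set $\Theta\subset S_x$ of measure $|\Theta|$,
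\[
v_\Theta(r)=\int_0^r\int_\Theta\omega\,d\xi\,dt.
\]
On $\Omega_x$ let $\lambda_x$ be the largest eigenvalue of $\nabla^2d_x$ restricted to $(\nabla d_x)^\perp$. We define
\[
V=(\kappa-K)_-,\qquad\psi_x=\big(\lambda_x-\ct(d_x)\big)_+\ \text{ on }\Omega_x\cap B_{\pi_K}(x).
\]
Along $\gamma_\xi$, for $t<\min\{c(\xi),\pi_K\}$, we have
\begin{equation}\label{eq:omega}
\omega'=(\Delta d_x)\,\omega\leq(n-1)(\ct+\psi_x)\,\omega.
\end{equation}
The excess does not change if distances and radii are multiplied by $\lambda$ and $K$ is multiplied by $\lambda^{-2}$. Also $k_0(x,R)\leq k_K(x,R)+|K|R^2$.

\subsection{Alexandrov spaces}
A complete length space $X$ has curvature $\geq K$ if every point has a neighbourhood in which
\begin{equation}\label{eq:four}
\cang_K(z;x_1,x_2)+\cang_K(z;x_2,x_3)+\cang_K(z;x_3,x_1)\leq2\pi
\end{equation}
whenever $z\notin\{x_1,x_2,x_3\}$. If the Hausdorff dimension of $X$ is finite, it is an integer and equals the box dimension of every ball. In this case $X$ has a unique tangent cone at each $x$, the Euclidean cone over the compact space of directions $\Sigma_x$. We refer to \cite{BGP,BBI}.

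\begin{theorem}\label{th:alex}
Let $X$ be an Alexandrov space of dimension $n\geq2$.
\begin{itemize}
\item[(i)] (Perelman \cite{Per2}) Every point has a neighbourhood that is pointed homeomorphic to its tangent cone.
\item[(ii)] (Perelman \cite{Per1}) If $X$ has curvature $\geq1$ and diameter $>\frac\pi2$, then $X$ is homeomorphic to a suspension.
\item[(iii)] (Wu \cite{Wu}; see also \cite[Section 4]{Fuj}) If every $\Sigma_x$ is homotopy equivalent to $\mathbb S^{n-1}$, then $X$ is a topological manifold.
\end{itemize}
\end{theorem}

Wu's theorem is formulated for homology manifolds. By (i), this property follows from the hypothesis of (iii).

\subsection{Critical points and coverings}
For $q\neq y$ in $M$ let $\Uparrow_q^y\subset S_q$ be the set of initial vectors of minimizing geodesics from $q$ to $y$. Let $\mu(q,y)$ be the distance from $0$ to the convex hull of $\Uparrow_q^y$. The point $q$ is \emph{critical} for $d_y$ if $\mu(q,y)=0$. Equivalently, every $\xi\in S_q$ makes an angle $\leq\frac\pi2$ with some element of $\Uparrow_q^y$. By the isotopy lemma \cite{GS,Che}, $d_y$ is a topologically trivial bundle over any compact interval in $(0,\infty)$ without critical values.

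Fix a coefficient field. The \emph{content} $\cont(x,r)$ is the rank of the map $H_*(B_r(x))\to H_*(B_{5r}(x))$. The following consequence of the Mayer-Vietoris spectral sequence does not involve curvature.

\begin{lemma}[Gromov \cite{Gro}; see {\cite[Section 5]{Che}}]\label{lem:MV}
For every $N$ there exists $A=A(n,N)\geq1$ such that for all $x_1,\dots,x_N\in M$ and $s>0$ the rank of
\[
H_*\Big(\bigcup_iB_s(x_i)\Big)\to H_*\Big(\bigcup_iB_{10^{n+1}s}(x_i)\Big)
\]
is at most $A\max\{\cont(x_i,10^js):1\leq i\leq N,\ 0\leq j\leq n\}$.
\end{lemma}

\subsection{Local contractibility}
A family of metric spaces is \emph{uniformly locally contractible} if for every $\epsilon>0$ there is $r>0$ such that every $r$-ball in these spaces contracts inside the concentric $\epsilon$-ball.

\begin{theorem}\label{th:LGC}
Let $(Y_i)$ be a uniformly locally contractible sequence of compact metric spaces.
\begin{itemize}
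\item[(i)] (Petersen \cite{Pet}) Let $Z_i$ be compact metric spaces of covering dimension $\leq n$. If $Z_i$ lies in the $o(1)$-neighbourhood of $Y_i$ in a common metric space, then for large $i$ there are continuous maps $Z_i\to Y_i$ that move points by $o(1)$. Continuous maps $Z_i\to Y_i$ at distance $o(1)$ from each other are, for large $i$, homotopic through homotopies with tracks of diameter $o(1)$.
\item[(ii)] (\cite{Pet,GPW,Fer}) If the $Y_i$ are closed $n$-manifolds and form a Gromov-Hausdorff precompact family, then they have finitely many homotopy types, and finitely many homeomorphism types if $n\neq3$.
\item[(iii)] If the $Y_i$ are closed $n$-manifolds and converge to a closed topological $n$-manifold $X$, then $Y_i$ is homeomorphic to $X$ for large $i$.
\end{itemize}
\end{theorem}

Part (iii) combines (i) with the $\alpha$-approximation theorem of Chapman and Ferry \cite{CF}. See \cite[Theorem 4.7]{LN} for that theorem in all dimensions.

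\section{1-dimensional estimates}

The next proposition is the estimate of Petersen and Wei \cite[Lemma 2.2]{PW}, with Aubry's weight \cite[Lemma 3.1]{Aub} for $K>0$. The only change is that the largest principal curvature of distance spheres replaces their mean curvature.

\begin{proposition}\label{prop:hess}
For $x\in M$ and $0<\rho<\pi_K$ we have
\[
\int_{B_\rho(x)}\psi_x^{2p}\,d\vol\leq C\int_{B_\rho(x)}V^p\,d\vol,
\]
where $C$ depends only on $n$, $p$ and an upper bound for $K\rho^2$ that is less than $\pi^2$.
\end{proposition}

\begin{proof}
Fix $\xi\in S_x$ and $T<\min\{c(\xi),\rho\}$. In a parallel frame along $\gamma_\xi$ the restriction $S$ of $\nabla^2d_x$ to $\dot\gamma_\xi^\perp$ satisfies the Riccati equation $S'+S^2+R(\cdot,\dot\gamma_\xi)\dot\gamma_\xi=0$, and $S=t^{-1}\mathrm{Id}+O(t)$. Its largest eigenvalue $\lambda$ is locally Lipschitz. At a point of differentiability let $e$ be a corresponding unit eigenvector. Since $\langle Se,e\rangle$ touches $\lambda$ from below at this point,
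\[
\lambda'=\langle S'e,e\rangle\leq-\lambda^2-K+V.
\]
We have $\ct'=-\ct^2-K$. Hence $\psi=\psi_x\circ\gamma_\xi$ satisfies $\psi=O(t)$ and
\[
\psi'\leq V-\psi^2-2\ct\cdot\psi\quad\text{a.e.}
\]
Let $w=1$ where $\ct\geq0$, and $w=(\sqrt K\sn)^{4p-n-1}$ where $\ct<0$. Then $w'=(4p-n-1)\min\{\ct,0\}w$. Together with \eqref{eq:omega} we obtain
\[
(w\psi^{2p-1}\omega)'\leq\big[(2p-1)V\psi^{2p-2}-(2p-n)\psi^{2p}\big]w\omega.
\]
The integral of the left hand side over $[0,T]$ is nonnegative. So H\"older's inequality gives
\[
\int_0^T\psi^{2p}w\omega\,dt\leq\Big(\frac{2p-1}{2p-n}\Big)^p\int_0^TV^pw\omega\,dt.
\]
Since $w(\rho)\leq w\leq1$, the claim follows by letting $T$ increase and integrating over $\xi$.
\end{proof}

We also need the volume comparison of \cite{PW} for sectors. We include the short proof.

\begin{lemma}\label{lem:vol}
Let $|K|\rho^2\leq\Lambda$, $0<r\leq\rho$, and let $\Theta\subset S_x$ be a Borel set. Then
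\[
\frac{v_\Theta(\rho)}{\rho^n}\leq C(n,p,\Lambda)\left(\frac{v_\Theta(r)}{r^n}+k_K(x,\rho)^p\,\frac{v(x,\rho)}{\rho^n}\right).
\]
\end{lemma}

\begin{proof}
We can assume $\rho=1$ and $|\Theta|>0$. Since the excess increases with $K$, we can also assume $K\leq0$. Then $\ct(t)\leq t^{-1}+\sqrt\Lambda$, and up to the cut time \eqref{eq:omega} gives
\[
(t\omega)'\leq n\omega+(n-1)t(\sqrt\Lambda+\psi_x)\omega.
\]
Let $\Psi=\|\psi_x\|_{L^{2p}(B_1(x))}$. Integration over $(0,r)\times\Theta$ and H\"older's inequality yield
\[
rv_\Theta'(r)\leq nv_\Theta(r)+(n-1)r\Big(\sqrt\Lambda\,v_\Theta(r)+\Psi\,v_\Theta(r)^{1-\frac1{2p}}\Big)\quad\text{a.e.}
\]
Hence $f(r)=(r^{-n}v_\Theta(r))^{1/2p}$ satisfies $f'\leq\sqrt\Lambda f+\Psi r^{-n/2p}$. Since $n<2p$, Gronwall's lemma gives $f(1)\leq C(f(r)+\Psi)$. By Proposition \ref{prop:hess}, $\Psi^{2p}\leq Ck_K(x,1)^pv(x,1)$.
\end{proof}

\section{Precompactness}

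\begin{corollary}\label{cor:vol}
There are $\delta_0\in(0,1]$ and $c,C>0$, depending only on $n,p,\Lambda$, such that $|K|\rho^2\leq\Lambda$ and $k_K(x,\rho)\leq\delta_0$ imply the following.
\begin{itemize}
\item[(i)] If $y=x$ and $r\leq\rho$, or if $|xy|\leq\frac\rho4$ and $r\leq\frac\rho2$, then
\[
v(y,r)\geq c\Big(\frac r\rho\Big)^nv(x,\rho),\qquad k_K(y,r)\leq C\Big(\frac r\rho\Big)^{2-\frac np}k_K(x,\rho).
\]
\item[(ii)] $v(x,\rho)\leq C\rho^n$, and $v_\Theta(\rho)\leq C\big(|\Theta|+k_K(x,\rho)^p\big)\rho^n$ for every Borel set $\Theta\subset S_x$.
\item[(iii)] For $s\leq\rho$, an $s$-separated subset of $B_{\rho/4}(x)$ has at most $C(\rho/s)^n$ points.
\end{itemize}
\end{corollary}

\begin{proof}
For $\Theta=S_x$ and small $\delta_0$ the last term in Lemma \ref{lem:vol} can be absorbed. This gives the volume bound in (i) for $y=x$. If $|xy|\leq\frac\rho4$, then $B_{\rho/4}(x)\subset B_{\rho/2}(y)\subset B_\rho(x)$. Hence $v(y,\frac\rho2)\geq c\,v(x,\rho)$ and $k_K(y,\frac\rho2)\leq Ck_K(x,\rho)$. After decreasing $\delta_0$ we can apply the first case to $B_{\rho/2}(y)$. The bound for $k_K(y,r)$ follows from the volume bound, because $B_r(y)\subset B_\rho(x)$.

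For (ii) let $r\to0$ in (i) and in Lemma \ref{lem:vol}. Part (iii) follows from (i) by counting disjoint balls of radius $\frac s2$.
\end{proof}

\begin{definition}
We say that $M$ has \emph{small excess at scale $\rho$} if $k_0(x,\rho)\leq\delta_0(n,p,0)$ for all $x\in M$.
\end{definition}

In this case
\begin{equation}\label{eq:decay}
k_0(x,r)\leq C(n,p)\,(r/\rho)^{2-\frac np}\qquad\forall x\in M,\ r\leq\rho.
\end{equation}
So Corollary \ref{cor:vol} applies with $K=0$ to all balls of radius at most $c(n,p)\rho$. Since $M$ is a length space, iterating (iii) shows that a ball of radius $R$ is covered by a number of $s$-balls that depends only on $n$, $p$, $R/\rho$ and $s/\rho$. In particular, the manifolds with small excess at scale $\rho$ and diameter at most $D$ form a Gromov-Hausdorff precompact class.

\begin{lemma}\label{lem:scale}
\begin{itemize}
\item[(i)] Let $\delta=\delta_0(n,p,|K|D^2)$. Let $M$ be closed with $d:=\diam M\leq D$ and $k_K(M)\leq\delta$. Then $M$ has small excess at scale $cd$. Moreover, $\vol M\leq Cd^n$, and $v(x,r)\geq c(r/d)^n\vol M$ for all $x$ and $r\leq d$. Here $c$ and $C$ depend only on $n,p,KD^2$.
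\item[(ii)] If $M$ satisfies \eqref{eq:TZ}, it has small excess at a scale $\rho(n,p,\varkappa,\Lambda)\in(0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
The ball $B_d(x)$ has full measure, so $k_K(x,d)=k_K(M)$. Corollary \ref{cor:vol} gives the volume bounds and $k_0(x,r)\leq C(r/d)^{2-n/p}+|K|D^2(r/d)^2$. This proves (i). Under \eqref{eq:TZ} we have $k_0(x,r)\leq(\Lambda/\varkappa)^{1/p}r^{2-n/p}$ for $r\leq1$, which proves (ii).
\end{proof}

\section{Triangle comparison}

We fix a compact interval $I\subset(-\infty,\pi^2)$ that contains $0$, and $L\in(1,\frac32]$ such that $L<\pi_K$ for all $K\in I$. In this section constants depend only on $n$, $p$ and $I$. For $K\in I$ and $t\in[0,L]$ we have $C^{-1}t\leq\sn(t)\leq Ct$. Let $\delta_0$ be the constant of Corollary \ref{cor:vol} for $\Lambda=16\max_{K\in I}|K|$. In the next three propositions we assume that $o\in M$ and $k>0$ satisfy
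\begin{equation}\label{eq:setup}
K\in I,\qquad k_K(o,4)\leq k\leq\delta_0.
\end{equation}

\subsection{Comparison on average}
For $x,y\in M$ let $E_{x,y}=\{w:P(x,y,w)<L\}$. For $w\in E_{x,y}\cap\Omega_x\cap\Omega_y$ we measure the failure of hinge comparison at $w$ by
\[
e_{x,y}(w)=\Big[\md|xy|-H\big(|wx|,|wy|,\langle\nabla d_x,\nabla d_y\rangle(w)\big)\Big]_+.
\]
Averaging over geodesics is in the spirit of Colding's $L^2$-Toponogov theorem \cite{Col}. The second step of the next proof is related to Chen's segment inequality \cite{Chen}.

\begin{proposition}\label{prop:average}
For all $x,y\in\bar B_1(o)$ we have
\[
\int_{E_{x,y}}e_{x,y}\,d\vol\leq Ck^{\frac1{2n}}v(o,4).
\]
\end{proposition}

\begin{proof}
Write $E=E_{x,y}$. It is contained in both $B_L(x)$ and $B_L(y)$, and these balls lie in $B_4(o)$. Hence Proposition \ref{prop:hess} and H\"older's inequality give
\begin{equation}\label{eq:psi}
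\int_E(\psi_x+\psi_y)\,d\vol\leq Ck^{\frac12}v(o,4).
\end{equation}
We use polar coordinates at $y$. The function $P(x,y,\gamma_\xi(t))$ is nondecreasing for $t<c(\xi)$. Therefore $E\cap\Omega_y=\{\gamma_\xi(t):0<t<T(\xi)\}$ with $T(\xi)\leq\min\{c(\xi),L\}$. By Fubini's theorem, for almost every $\xi$ we have $\gamma_\xi(t)\in\Omega_x$ for almost every $t<T(\xi)$. We fix such a $\xi$ and write $\gamma=\gamma_\xi$ and $T=T(\xi)$.

\smallskip\noindent\textbf{1.}
The function $\md(d_x)$ is $C$-Lipschitz and locally semiconcave on $B_L(x)$. We will not need a bound for its semiconcavity constant. On $\Omega_x\cap B_L(x)$ we have
\[
\nabla^2\md(d_x)\leq\big(\cs(d_x)+\sn(d_x)\psi_x\big)g.
\]
Let $u=\md(d_x)\circ\gamma$. By semiconcavity $u''$ is a measure with nonpositive singular part. By the choice of $\xi$ it follows that
\[
u''+Ku-1\leq C\,\psi_x\circ\gamma\quad\text{as measures on }(0,T).
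\]
With $u'$ denoting the right derivative, set
\[
W(t)=u(0)-\cs(t)u(t)-\md(t)+\sn(t)u'(t).
\]
Then $|W(t)|\leq Ct$ and $W'=\sn\cdot(u''+Ku-1)$. If $\gamma(t)\in\Omega_x$, then $u'=\sn(d_x)\langle\nabla d_x,\nabla d_y\rangle$ at this point, and therefore $e_{x,y}(\gamma(t))=W(t)_+$.

Let $\eta\in(0,1]$. We set $G(t)=0$ for $t\leq\eta$ and
\[
G(t)=\min\Big\{1,\int_\eta^t\psi_x(\gamma(s))\,ds\Big\}\quad\text{for }\eta<t<T.
\]
For $t>\eta$ we have both $W(t)\leq C$ and $W(t)\leq C\eta+C\int_\eta^t\psi_x\circ\gamma$. Thus
\begin{equation}\label{eq:eG}
e_{x,y}(\gamma(t))\leq C\big(\eta+G(t)\big)\quad\text{for a.e. }t\in(0,T).
\end{equation}

\smallskip\noindent\textbf{2.}
Let $J=\omega/\sn^{n-1}$. By \eqref{eq:omega} we have $J'\leq(n-1)\psi_yJ$. Since $0\leq G\leq1$,
\[
(GJ)'\leq\big(\psi_x+(n-1)\psi_y\big)J\quad\text{a.e. on }(\eta,T).
\]
We integrate from $\eta$, where $G$ vanishes. This gives
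\[
G(t)\,\omega(t,\xi)\leq C\eta^{1-n}\int_0^T(\psi_x+\psi_y)\,\omega\,ds\qquad\forall t\in(0,T).
\]
Now we integrate over $t$ and $\xi$. With \eqref{eq:psi} and \eqref{eq:eG} we get
\[
\int_Ee_{x,y}\,d\vol\leq C\big(\eta+\eta^{1-n}k^{\frac12}\big)v(o,4).
\]
The claim follows with $\eta=k^{1/2n}$.
\end{proof}

\subsection{A midpoint inequality}
Let $m$ be a midpoint of $y_-$ and $y_+$, so that $|my_\pm|=\frac12|y_-y_+|=:h>0$. For $x\in M$ we set
\[
Q(x)=\md|xy_-|+\md|xy_+|-2\cs(h)\md|xm|-2\md(h).
\]
This quantity vanishes in the model plane. We estimate it in two ways.

\begin{proposition}\label{prop:mid}
If $x,y_\pm,m\in\bar B_1(o)$ and $P(x,y_-,y_+)\leq1$, then $Q(x)\leq Ck^\beta$, where $\beta=\frac1{4n(n+1)}$.
\end{proposition}

\begin{proof}
Let $a=|xm|$ and $\eta=(L-1)k^{2\beta}$. The triples $(x,y_\pm,m)$ and $(y_-,y_+,m)$ have $P\leq1$. Hence $B_\eta(m)$ is contained in each of the sets $E_{x,y_\pm}$ and $E_{y_-,y_+}$. By Corollary \ref{cor:vol}, $v(m,\eta)\geq c\eta^nv(o,4)$. So Proposition \ref{prop:average} provides a point $w\in B_\eta(m)\cap\Omega_x\cap\Omega_{y_-}\cap\Omega_{y_+}$ with
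\[
e_{x,y_-}(w)+e_{x,y_+}(w)+e_{y_-,y_+}(w)\leq C\eta^{-n}k^{\frac1{2n}}\leq Ck^{2\beta}.
\]
Let $\xi,\xi_-,\xi_+\in S_w$ be the gradients of $d_x,d_{y_-},d_{y_+}$ at $w$. The function $H$ is $C$-Lipschitz on $[0,L]^2\times[-1,1]$, so we can replace distances from $w$ by distances from $m$:
\begin{align}
\md|xy_\pm|&\leq H(a,h,\langle\xi,\xi_\pm\rangle)+Ck^{2\beta},\label{eq:h1}\\
\md(2h)&\leq H(h,h,\langle\xi_-,\xi_+\rangle)+Ck^{2\beta}.\label{eq:h2}
\end{align}
Since $\md(2h)=H(h,h,-1)$, inequality \eqref{eq:h2} says that
\[
\tfrac12\sn(h)^2|\xi_-+\xi_+|^2=\sn(h)^2\big(1+\langle\xi_-,\xi_+\rangle\big)\leq Ck^{2\beta}.
\]
Adding the two inequalities \eqref{eq:h1} we obtain
\[
Q(x)\leq-\sn(a)\sn(h)\langle\xi,\xi_-+\xi_+\rangle+Ck^{2\beta}\leq Ck^\beta.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:short}
Under the same assumptions $Q(x)\leq Ch^{1+\tau}$, where $\tau=\frac\sigma{2+\sigma}$ and $\sigma=\beta(2-\frac np)$.
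\end{proposition}

\begin{proof}
Define $\ell$ by $\ell^{2+\sigma}=h^2$. Then $h^2/\ell=h^{1+\tau}$. Since $Q(x)\leq C$, we can assume that $h$ is so small that $2h\leq\ell\leq\frac14$ and, by Corollary \ref{cor:vol},
\[
k_K(m,8\ell)\leq C\ell^{2-\frac np}\leq\delta_0.
\]
If $|x'm|\leq\ell$, then $P(x',y_-,y_+)\leq\ell+2h\leq2\ell$. We divide distances by $2\ell$. This replaces $K$ by $4\ell^2K\in I$, and Proposition \ref{prop:mid} applies with centre $m$. Scaling back, we get
\begin{equation}\label{eq:near}
Q(x')\leq C\ell^{2+\sigma}=Ch^2\qquad\text{if }|x'm|\leq\ell.
\end{equation}
This proves the claim if $|xm|\leq\ell$.

Otherwise let $x'$ be the point at distance $\ell$ from $m$ on a minimizing geodesic from $m$ to $x$. Set $Q_0(w)=|wy_-|+|wy_+|-2|wm|$. The triangle inequality gives $Q_0(x)\leq Q_0(x')$. Since $\big||wy_\pm|-|wm|\big|\leq h$, Taylor's formula gives
\[
\big|Q(w)-\sn(|wm|)\,Q_0(w)\big|\leq Ch^2\qquad\text{for }w\in\{x,x'\}.
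\]
With \eqref{eq:near} it follows that $Q_0(x)\leq Q_0(x')\leq Ch^2/\ell$, and then $Q(x)\leq Ch^2/\ell$.
\end{proof}

\subsection{Summation over scales}

\begin{proof}[Proof of Theorem \ref{th:top}]
\textbf{1.} Let $I$ be the interval with endpoints $0$ and $KR^2$. Since comparison angles are at most $\pi$, we can assume that $k_K(z,4R)$ is smaller than any given constant depending on $n,p,I$. Let $r=P(x,y,z)\leq R$. By Corollary \ref{cor:vol} we then have $k_K(z,4r)\leq Ck_K(z,4R)<\delta_0$. We rescale so that $r=1$. It suffices to show
\[
\theta\geq\tilde\theta-Ck^\alpha,\qquad\tilde\theta:=\cang_K(z;x,y),
\]
for every $k>0$ such that \eqref{eq:setup} holds with $o=z$. By symmetry let $a:=|zx|\geq b:=|zy|$. Since $a+b\geq P(x,y,z)=1$, we have $a\in[\frac12,1]$.

\smallskip\noindent\textbf{2.}
Let $\gamma:[0,b]\to M$ be the given geodesic from $z$ to $y$, and let $u=\md(d_x)\circ\gamma$. We consider
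\[
F(t)=\frac{u(t)-\cs(t)u(0)-\md(t)}{\sn(t)}.
\]
By \eqref{eq:cos} we have $F(b)=-\sn(a)\cos\tilde\theta$. The first variation formula for the given geodesic from $z$ to $x$ yields $d_x(\gamma(t))\leq a-t\cos\theta+o(t)$. Hence
\[
\limsup_{t\to0}F(t)\leq-\sn(a)\cos\theta.
\]
For $0<h\leq\frac b2$ the identities \eqref{eq:double} give
\[
F(2h)-F(h)=\frac{u(2h)+u(0)-2\cs(h)u(h)-2\md(h)}{\sn(2h)}.
\]
The numerator is $Q(x)$ for $(y_-,m,y_+)=(z,\gamma(h),\gamma(2h))$, and these points satisfy the assumptions of Propositions \ref{prop:mid} and \ref{prop:short}. With $\epsilon=\frac\tau{2+2\tau}$ we obtain
\[
F(2h)-F(h)\leq\frac Ch\min\{k^\beta,h^{1+\tau}\}\leq\frac Ch\,k^{\beta\epsilon}h^{(1+\tau)(1-\epsilon)}=Ck^{\beta\epsilon}h^{\frac\tau2}.
\]

\smallskip\noindent\textbf{3.}
We sum over $h=2^{-j}b$, $j\geq1$, and divide by $\sn(a)\geq c$. This gives
\[
\cos\theta-\cos\tilde\theta\leq Ck^{\beta\epsilon}.
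\]
If $\theta\leq\tilde\theta$, the left hand side is at least $1-\cos(\tilde\theta-\theta)\geq\frac2{\pi^2}(\tilde\theta-\theta)^2$. The theorem follows with $\alpha=\beta\epsilon/2$.
\end{proof}

Together with \eqref{eq:decay} we get the form that is used in most applications.

\begin{corollary}\label{cor:small}
Let $M$ have small excess at scale $\rho$, and let $\nu=\alpha(2-\frac np)$. In every triangle of perimeter at most $r\leq\frac\rho2$ we have
\[
\theta\geq\cang_0(z;x,y)-C(n,p)\,(r/\rho)^\nu.
\]
In particular, if $z$ is critical for $d_y$, then $\cang_0(z;x,y)\leq\frac\pi2+C(r/\rho)^\nu$.
\end{corollary}

\section{Stability}

\begin{proof}[Proof of Theorem \ref{th:limit}]
For each $R$, Corollary \ref{cor:vol} applies to $B_{4R}(o_i)$ if $i$ is large. By part (iii) and Gromov's compactness theorem a subsequence converges to a proper length space $X$ of Hausdorff dimension at most $n$.

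Let $r=\min\{1,\frac12\pi_K\}$. Consider points $z,x_1,x_2,x_3\in X$ with $x_j\neq z$ and mutual distances less than $\frac r2$. We approximate them by $z_i,x_{j,i}\in M_i$ and join $z_i$ to each $x_{j,i}$ by a minimizing geodesic. The three angles at $z_i$ have sum at most $2\pi$. By Corollary \ref{cor:vol}(i) we have $k_K(z_i,4r)\to0$. Hence Theorem \ref{th:top} gives \eqref{eq:four} in the limit.
\end{proof}

The theorem applies to closed manifolds with $k_K(M_i)\to0$ whose diameters converge to a positive number. Indeed, $k_K(x,R)=(R/\diam M)^2k_K(M)$ for $R\geq\diam M$, and smaller radii are covered by Corollary \ref{cor:vol}(i).

In the next two proofs we can assume that the limit is not a point. By Lemma \ref{lem:scale} the approximating manifolds $M_i$ then have small excess at a common scale $\rho$.

\begin{proof}[Proof of Corollary \ref{cor:tangent}]
\textbf{1.} By \eqref{eq:decay} and Theorem \ref{th:limit}, applied to rescalings of the $M_i$, every blow up sequence of $X$ subconverges, and the limit is an Alexandrov space of nonnegative curvature.

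\smallskip\noindent\textbf{2.}
Let $z\in M_i$, $r\leq\frac\rho8$, $x,y\in\bar B_r(z)$ and $\lambda\in(0,1)$. Let $x_\lambda,y_\lambda$ lie on minimizing geodesics from $z$ to $x,y$ with $|zx_\lambda|=\lambda|zx|$ and $|zy_\lambda|=\lambda|zy|$. A minimizing geodesic from $y_\lambda$ to $x$ forms two angles of sum $\pi$ with the geodesic from $z$ to $y$. We apply Corollary \ref{cor:small} to both. The two laws of cosines, weighted with $1-\lambda$ and $\lambda$, add up to
\[
|xy_\lambda|^2\geq(1-\lambda)|xz|^2+\lambda|xy|^2-\lambda(1-\lambda)|zy|^2-4\epsilon\lambda|zy|\,|xy_\lambda|,
\]
where $\epsilon=C(r/\rho)^\nu$. This also holds in the degenerate cases. We use it again with $(y_\lambda,x)$ in place of $(x,y)$ and combine the two inequalities. Since $|xy_\lambda|\leq2r$ and $|x_\lambda y_\lambda|\leq2\lambda r$, the result is
\begin{equation}\label{eq:expand}
\lambda^{-2}|x_\lambda y_\lambda|^2\geq|xy|^2-16\epsilon r^2.
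\end{equation}
Passing to the limit along an ultrafilter, we obtain for $z\in X$ maps $\bar B_r(z)\to\bar B_{\lambda r}(z)$ that fix $z$ and satisfy \eqref{eq:expand}.

\smallskip\noindent\textbf{3.}
Let $T$ and $T'$ be tangent cones at $z$ along scales $r_j$ and $r_j'$. After passing to a subsequence of the latter we have $r_j'<r_j$. The error in \eqref{eq:expand} does not depend on $\lambda$. So for every $R$ we obtain in the limit a pointed noncontracting map from the closed $R$-ball of $T$ to that of $T'$. By symmetry there is also one in the opposite direction. A noncontracting self-map of a compact metric space is a surjective isometry \cite[Section 1.6]{BBI}. Hence the two balls are pointed isometric for every $R$, and so are $T$ and $T'$.

Finally, the tangent cone of $T$ at its base point is a tangent cone of $X$ at $z$. Thus it is isometric to $T$, and $T$ is a Euclidean cone.
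\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fib}]
We use the construction of Fukaya \cite{Fuk} and Yamaguchi \cite{Yam}.

\smallskip\noindent\textbf{1.}
Let $4a$ be the injectivity radius of $N$. Let $\chi$ be smooth, equal to $1$ on $[0,a]$ and to $0$ on $[2a,\infty)$, with $\chi'<0$ in between. The smooth functions $\chi(d_q)$, $q\in N$, separate points and tangent vectors of $N$. So finitely many of them define an embedding $\iota=(\chi(d_{q_j}))_j:N\to\R^m$. Choose $q_{j,i}\in M_i$ with $q_{j,i}\to q_j$, and define $\Phi_i:M_i\to\R^m$ by
\[
\Phi_i^j(z)=\fint_{B_{1/i}(q_{j,i})}\chi(|qz|)\,d\vol(q).
\]
Since cut loci are null sets, $\Phi_i$ is of class $C^1$, and $\Phi_i\to\iota$ uniformly. Let $\Pi$ be the nearest point projection onto $\iota(N)$. For large $i$ the maps $f_i=\iota^{-1}\circ\Pi\circ\Phi_i$ are defined and are $o(1)$-Gromov-Hausdorff approximations.

\smallskip\noindent\textbf{2.}
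Suppose that minimizing geodesics $\gamma_i,\gamma_i'$ from $z_i\in M_i$ converge to nonconstant geodesics $\gamma,\gamma'$ from $z\in N$. We apply Corollary \ref{cor:small} to initial segments of length $t$, and let first $i\to\infty$ and then $t\to0$. This gives
\begin{equation}\label{eq:lsc}
\liminf\angle(\gamma_i,\gamma_i')\geq\angle(\gamma,\gamma').
\end{equation}
Let $z_i\to z$ and let $\zeta\in T_zN$ be a unit vector. Let $\zeta_i^\pm$ be initial vectors of minimizing geodesics from $z_i$ to points that converge to $\exp_z(\pm a\zeta)$. By \eqref{eq:lsc}, $|\zeta_i^++\zeta_i^-|\to0$. Now let $w_i\to w$ with $a\leq|zw|\leq2a$, let $\xi_i\in\Uparrow_{z_i}^{w_i}$, and let $\xi$ be the unique element of $\Uparrow_z^w$. By \eqref{eq:lsc} we have $\limsup\langle\xi_i,\zeta_i^\pm\rangle\leq\pm\langle\xi,\zeta\rangle$. Therefore $\langle\xi_i,\zeta_i^+\rangle\to\langle\xi,\zeta\rangle$.

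It follows that $d\Phi_i(\zeta_i^+)\to d\iota(\zeta)$, and hence $df_i(\zeta_i^+)\to\zeta$. Applying this to a basis of $T_zN$, we see that $df_i$ is onto at $z_i$ for large $i$. The same holds along subsequences, so by compactness $f_i$ is a submersion for large $i$. A smooth map that is sufficiently $C^1$-close to $f_i$ is a fibre bundle by Ehresmann's theorem.
\end{proof}

\begin{example}\label{ex:sharp}
Let $n\geq3$. We use thin necks, as in Aubry's examples for Ricci curvature \cite{Aub}. Let $W:\R\to\R$ be smooth and convex with $W(s)=|s|$ for $|s|\geq1$, and set $w(s)=\epsilon^{-1}W(\epsilon s)$. The metric $e^{2w}(ds^2+g_{\mathbb S^{n-1}})$ on $\R\times\mathbb S^{n-1}$ has two ends, each isometric to the complement of a Euclidean ball. Its curvature operator has the eigenvalues $-e^{-2w}w''$ and $e^{-2w}(1-w'^2)\geq0$. Hence
\[
\int\kappa_-^{n/2}\,d\vol=|\mathbb S^{n-1}|\int_\R(w'')^{n/2}ds=C\epsilon^{\frac n2-1}.
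\]
This integral is scale invariant. So one can form connected sums of flat tori along arbitrarily small necks with arbitrarily small $\int\kappa_-^{n/2}$.

Connected sums of two fixed tori converge to a wedge, which is not an Alexandrov space. Thus Theorem \ref{th:limit} fails for $p=\frac n2$. So does Theorem \ref{th:top}, which would imply \eqref{eq:four} for the wedge. Attaching many small tori to a fixed one shows the same for Theorems \ref{th:betti} and \ref{th:stab}.
\end{example}

\section{Betti numbers}

We follow Gromov's argument \cite{Gro,Che}. Wei \cite{Wei} used it with an approximate comparison theorem for manifolds with lower bounds on Ricci curvature and conjugate radius.

Let $M$ be closed with small excess at scale $\rho$. We choose $r_0=c(n,p)\rho$ so small that the error in Corollary \ref{cor:small} is at most $\frac1{20}$ for perimeters up to $12r_0$, and that Corollary \ref{cor:vol} applies to all balls of radius at most $4r_0$.

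\begin{lemma}\label{lem:crit}
Let $q_1,\dots,q_m$ be critical points of $d_y$ with $|yq_1|\leq3r_0$ and $|yq_{j+1}|\leq\frac35|yq_j|$. Then $m\leq m(n)$.
\end{lemma}

\begin{proof}
Let $i<j$. By Corollary \ref{cor:small} we have $\cang_0(q_j;q_i,y)\leq\frac\pi2+\frac1{20}$. By the law of sines $\cang_0(q_i;q_j,y)\leq\arcsin\frac35<\frac{13}{20}$. Hence $\cang_0(y;q_i,q_j)\geq\frac\pi2-\frac7{10}$. Again by Corollary \ref{cor:small}, minimizing geodesics from $y$ to the points $q_j$ make pairwise angles of at least $\frac\pi2-\frac34>\frac\pi4$. The number of such directions is bounded in terms of $n$.
\end{proof}

\begin{proposition}\label{prop:cont}
For all $x\in M$ and $r\leq r_0$ we have $\cont(x,r)\leq C(n,p)$.
\end{proposition}

\begin{proof}
To a pair $(x,r)$ we assign a new pair $(x',r')$ with $r'\leq\frac r2$ and $B_{5r'}(x')\subset B_{5r}(x)$. There are two cases.

\smallskip\noindent\emph{Case 1: for some $x'\in B_{2r}(x)$ the function $d_{x'}$ has no critical value in $[\frac r2,3r]$.} Set $r'=\frac r2$. We have $B_r(x)\subset B_{3r}(x')\subset B_{5r}(x)$. By the isotopy lemma the inclusion $B_{r'}(x')\subset B_{3r}(x')$ is a homotopy equivalence. Hence $\cont(x,r)\leq\cont(x',r')$.

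\smallskip\noindent\emph{Case 2: there is no such point.} By Corollary \ref{cor:vol}(iii) we can cover $B_r(x)$ by $N(n,p)$ balls of radius $10^{-n-1}r$ with centres in $B_r(x)$. Lemma \ref{lem:MV} gives $x'\in B_r(x)$ and $r'\leq\frac r{10}$ with $\cont(x,r)\leq A\cont(x',r')$, where $A=A(n,p)$. In this case $B_{5r'}(x')\subset B_{2r}(x)$.

\smallskip
We iterate until we reach a pair $(y,s)$ with $s$ below the injectivity radius of $M$. Its content is $1$. If Case 2 occurred at a pair $(x_j,r_j)$, then $y\in B_{2r_j}(x_j)$, so $d_y$ has a critical value in $[\frac12r_j,3r_j]$. All later radii are at most $\frac1{10}r_j$. Thus the corresponding critical points satisfy the assumptions of Lemma \ref{lem:crit}, and Case 2 occurred at most $m(n)$ times. It follows that $\cont(x,r)\leq A^{m(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:betti}]
By Lemma \ref{lem:scale}, $M$ has small excess at scale $\rho=c\diam M$. We cover $M$ by $N(n,p,KD^2)$ balls of radius $s=10^{-n}r_0$. For this cover the map in Lemma \ref{lem:MV} is the identity of $H_*(M;\mathbb F)$. Proposition \ref{prop:cont} bounds all contents that appear there.
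\end{proof}

\section{The noncollapsed case}

The following volume estimate is modelled on the argument of Grove and Petersen \cite{GP}.

\begin{lemma}\label{lem:band}
For every $\epsilon>0$ there exists $\lambda=\lambda(n,p,\epsilon)\in(0,\frac18)$ with the following property. Let $M$ have small excess at scale $\rho$. If $r\leq\lambda\rho$, $0<|qy|\leq\lambda r$ and $\mu(q,y)\leq\lambda$, then
\[
\vol\big\{w\in B_r(q):|wq|\leq|wy|+\lambda|qy|\big\}\leq\epsilon r^n.
\]
\end{lemma}

\begin{proof}
Let $s=|qy|$. Consider a point $w$ of this set with $t:=|wq|\geq\sqrt\lambda\,r$, and let $\xi\in\Uparrow_q^w$. Then
\[
\cos\cang_0(q;w,y)\leq\frac{t^2+s^2-(t-\lambda s)^2}{2ts}\leq\lambda+\frac s{2t}\leq2\sqrt\lambda.
\]
By Corollary \ref{cor:small} we have $\langle\xi,\zeta\rangle\leq\lambda':=2\sqrt\lambda+C\lambda^\nu$ for all $\zeta\in\Uparrow_q^y$.

By Carath\'eodory's theorem there is a convex combination $\sum_{j=0}^nc_j\zeta_j$ of elements of $\Uparrow_q^y$ with norm at most $\lambda$. We choose it independently of $w$, with $c_0\geq\frac1{n+1}$. Then $c_0\langle\xi,\zeta_0\rangle\geq-\lambda-\lambda'\geq-2\lambda'$. So $\xi$ lies in the band
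\[
\Theta=\{\xi\in S_q:|\langle\xi,\zeta_0\rangle|\leq2(n+1)\lambda'\},
\]
and $|\Theta|\leq C\lambda'$. By \eqref{eq:decay} and Corollary \ref{cor:vol}(ii), for small $\lambda$ the volume in question is at most
\[
v(q,\sqrt\lambda\,r)+v_\Theta(r)\leq C\big(\lambda^{\frac n2}+\lambda'+\lambda^{2p-n}\big)r^n\leq\epsilon r^n.\qedhere
\]
\end{proof}

By Lemma \ref{lem:scale} the manifolds in Theorem \ref{th:stab} have diameter bounded from below. Hence there are $\rho,\varkappa>0$, depending only on $n,p,K,D,v_0$, such that
\begin{equation}\label{eq:noncol}
\begin{gathered}
M\text{ has small excess at scale }\rho,\\
v(x,r)\geq\varkappa r^n\quad\forall x\in M,\ r\leq\rho.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:LGC}
There exists $\lambda=\lambda(n,p,\varkappa)>0$ such that under \eqref{eq:noncol} every ball $B_r(x)$ with $r\leq\lambda^2\rho$ contracts inside $B_{2r/\lambda}(x)$.
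\end{proposition}

\begin{proof}
Let $\lambda$ be given by Lemma \ref{lem:band} for $\epsilon=2^{-n-2}\varkappa$, and set $R=\lambda\rho$. Suppose that $0<|xy|<\lambda R$ and that both $\mu(x,y)$ and $\mu(y,x)$ are at most $\lambda$. Each $w\in B_{R/2}(x)$ lies in $B_R(y)$ and satisfies $|wx|\leq|wy|$ or $|wy|\leq|wx|$. So the lemma gives $v(x,\frac R2)\leq2\epsilon R^n$, which contradicts \eqref{eq:noncol}.

Therefore at every point $(x,y)$ of $U=\{0<|xy|<\lambda R\}\subset M\times M$ there is a unit vector $(\xi,\zeta)$ with
\[
\langle\xi,\dot\gamma(0)\rangle-\langle\zeta,\dot\gamma(|xy|)\rangle>\lambda
\]
for all minimizing unit speed geodesics $\gamma$ from $x$ to $y$. This condition is convex in $(\xi,\zeta)$, and it is open because limits of minimizing geodesics are minimizing. A partition of unity gives a smooth vector field on $U$ of norm at most $1$ that satisfies it.

Along the flow of this field the distance decreases with speed at least $\lambda$. So the trajectory of $(x,y)$ reaches the diagonal within time and length $|xy|/\lambda$. We stop it there. By the length bound the stopped flow is continuous, also on the diagonal. The two components of the trajectory form a path from $x$ to $y$ of length at most $2|xy|/\lambda$ that depends continuously on $(x,y)$. We contract $B_r(x)$ along these paths.
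\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}(i)]
The class is precompact and, by Proposition \ref{prop:LGC}, uniformly locally contractible. For $n\neq3$ the claim on homeomorphism types is Theorem \ref{th:LGC}(ii). For $n=3$ it follows from the finiteness of homotopy types, since by geometrization a homotopy type contains only finitely many closed $3$-manifolds. Finally, a closed topological manifold of dimension $n\neq4$ has only finitely many smooth structures up to diffeomorphism (see \cite{KS} for $n\geq5$).
\end{proof}

For part (ii) we determine the homotopy type of the spaces of directions. Under a pointwise curvature bound they are spheres by a theorem of Kapovitch \cite{Kap}. The choice of the base point below goes back to Shioya and Yamaguchi \cite{ShY}, and the way to conclude is as in \cite{LN}.

\begin{proof}[Proof of Theorem \ref{th:stab}(ii)]
By Theorem \ref{th:limit}, $X$ is an Alexandrov space. We have $\vol M_i\geq v_0$ and, by Corollary \ref{cor:vol}(ii), $v(\cdot,r)\leq Cr^n$ for small $r$. So at least $cr^{-n}$ balls of radius $r$ are needed to cover $X$, and $\dim X=n$. By Theorem \ref{th:alex}(iii), Theorem \ref{th:LGC}(iii) and Proposition \ref{prop:LGC} it suffices to show that $\Sigma=\Sigma_x$ is homotopy equivalent to $\mathbb S^{n-1}$ for every $x\in X$.

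Let $T$ be the cone over $\Sigma$, with vertex $o$. We identify $\Sigma$ with the unit sphere of $T$. Rescaling $M_i$ by factors that tend to $\infty$ slowly enough, we obtain manifolds $(N_i,x_i)$ that converge to $(T,o)$. They satisfy \eqref{eq:noncol} with the same $\varkappa$ and with scales $\rho_i\to\infty$.

\smallskip\noindent\textbf{1.} \emph{Choice of base points.}
Let $\xi_1,\dots,\xi_m$ be $\frac\pi6$-dense in $\Sigma$. For $z\in T$ with $0<t=|oz|\leq\frac1{10}$ choose $\xi_j$ within angle $\frac\pi6$ of $z$. Every $w\in\bar B_{1/10}(\xi_j)\subset T$ makes an angle of at most $\frac\pi3$ with $z$ at $o$. Hence
\[
|wz|^2\leq|wo|^2+t^2-t|wo|\leq\big(|wo|-\tfrac t4\big)^2.
\]
Choose $\xi_{j,i}\in N_i$ with $\xi_{j,i}\to\xi_j$. Set $B_{j,i}=B_{1/10}(\xi_{j,i})$ and
\[
F_i(z)=\min_j\fint_{B_{j,i}}\big(|wz|-|wx_i|\big)\,d\vol(w).
\]
Then $F_i(x_i)=0$, and $F_i(z)\leq-\frac14|zx_i|+o(1)$ uniformly on $\bar B_{1/10}(x_i)$. Let $y_i$ be a maximum point of $F_i$ on this ball. It follows that $|x_iy_i|\to0$.

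\smallskip\noindent\textbf{2.} \emph{Claim. For large $i$ the function $d_{y_i}$ has no critical value in $(0,10]$.}

Assume that along a subsequence $q_i$ is critical for $d_{y_i}$, that $s_i=|q_iy_i|\leq10$, and that $q_i\to q\in T$. If $q\neq o$, choose points $w_i$ that converge to $2q$. Then $\cang_0(q_i;w_i,y_i)\to\pi$, which contradicts Corollary \ref{cor:small}. So $s_i\to0$.

By Corollary \ref{cor:small} we have $\cang_0(q_i;w,y_i)\leq\frac\pi2+o(1)$ uniformly for $w\in B_{j,i}$. By the law of cosines
\[
|wq_i|-|wy_i|\geq-o(1)\,s_i\qquad\forall w\in B_{j,i}.
\]
On the other hand, $B_{j,i}\subset B_2(q_i)$ and $\vol B_{j,i}\geq10^{-n}\varkappa$. For large $i$ we can apply Lemma \ref{lem:band} with $r=2$ and $\epsilon=\frac12\,20^{-n}\varkappa$. It shows that $|wq_i|-|wy_i|\geq\lambda s_i$ on at least half of the volume of each $B_{j,i}$, where $\lambda>0$ does not depend on $i$. Therefore
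\[
F_i(q_i)\geq F_i(y_i)+\big(\tfrac\lambda2-o(1)\big)s_i.
\]
This contradicts the choice of $y_i$ and proves the claim.

\smallskip\noindent\textbf{3.} \emph{Comparison of annuli.}
Let $\mathcal A_i(a,b)=\{a\leq d_{y_i}\leq b\}\subset N_i$ and $\mathcal A(a,b)=\{a\leq d_o\leq b\}\subset T$ for $0<a<b\leq10$. Small distance spheres in $N_i$ are spheres. So by step 2 and the isotopy lemma, $\mathcal A_i(a,b)$ is homeomorphic to $\mathbb S^{n-1}\times[a,b]$. Similarly $\mathcal A(a,b)=\Sigma\times[a,b]$. In both families all inclusions are homotopy equivalences.

The $N_i$ are uniformly locally contractible by Proposition \ref{prop:LGC}. The compact space $\mathcal A(1,9)$ is locally contractible by Theorem \ref{th:alex}(i), hence uniformly so. Theorem \ref{th:LGC}(i) gives continuous maps $f_i:\mathcal A(1,9)\to N_i$ and $g_i:\mathcal A_i(1,9)\to\mathcal A(1,9)$ that move points by $o(1)$. It also shows that for large $i$ the compositions
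\begin{gather*}
\mathcal A(\tfrac92,\tfrac{11}2)\xrightarrow{f_i}\mathcal A_i(4,6)\xrightarrow{g_i}\mathcal A(3,7),\\
\mathcal A_i(4,6)\xrightarrow{g_i}\mathcal A(3,7)\xrightarrow{f_i}\mathcal A_i(2,8)
\end{gather*}
are homotopic to the inclusions. Thus $g_i:\mathcal A_i(4,6)\to\mathcal A(3,7)$ has a right and a left homotopy inverse. Hence $\Sigma$ is homotopy equivalent to $\mathbb S^{n-1}$.
\end{proof}

\begin{thebibliography}{BRRT26}
\small

\bibitem[AZ67]{AZ} A.~D. Aleksandrov and V.~A. Zalgaller, \emph{Intrinsic geometry of surfaces}, Amer. Math. Soc., 1967.

\bibitem[Aub07]{Aub} E.~Aubry, \emph{Finiteness of $\pi_1$ and geometric inequalities in almost positive Ricci curvature}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).

\bibitem[BRRT26]{BRRT} M.~Braun, C.~Rigoni, C.~Rose and D.~Tewodrose, \emph{Doubling, Poincar\'e and Gromov-Hausdorff precompactness for tamed spaces}, arXiv:2610.11478.

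\bibitem[BBI01]{BBI} D.~Burago, Y.~Burago and S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.

\bibitem[BGP92]{BGP} Y.~Burago, M.~Gromov and G.~Perelman, \emph{A.~D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992).

\bibitem[CMT23]{CMT2} G.~Carron, I.~Mondello and D.~Tewodrose, \emph{Kato meets Bakry-\'Emery}, arXiv:2305.07428.

\bibitem[CMT24]{CMT1} G.~Carron, I.~Mondello and D.~Tewodrose, \emph{Limits of manifolds with a Kato bound on the Ricci curvature}, Geom. Topol. \textbf{28} (2024).

\bibitem[Cha18]{Cha} Y.~K. Chahine, \emph{Volume estimates for tubes around submanifolds using integral curvature bounds}, arXiv:1810.01935.

\bibitem[CF79]{CF} T.~A. Chapman and S.~Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. \textbf{101} (1979).

\bibitem[Che91]{Che} J.~Cheeger, \emph{Critical points of distance functions and applications to geometry}, Lecture Notes in Math. 1504, Springer, 1991.

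\bibitem[Che20]{Chen} L.~Chen, \emph{Segment inequality and almost rigidity structures for integral Ricci curvature}, arXiv:2010.01269.

\bibitem[Col96]{Col} T.~H. Colding, \emph{Shape of manifolds with positive Ricci curvature}, Invent. Math. \textbf{124} (1996).

\bibitem[DWZ18]{DWZ} X.~Dai, G.~Wei and Z.~Zhang, \emph{Local Sobolev constant estimate for integral Ricci curvature bounds}, Adv. Math. \textbf{325} (2018).

\bibitem[Fer94]{Fer} S.~Ferry, \emph{Topological finiteness theorems for manifolds in Gromov-Hausdorff space}, Duke Math. J. \textbf{74} (1994).

\bibitem[Fuj24]{Fuj} T.~Fujioka, \emph{Alexandrov spaces are CS sets}, arXiv:2404.14587.

\bibitem[Fuk87]{Fuk} K.~Fukaya, \emph{Collapsing Riemannian manifolds to ones of lower dimensions}, J. Differential Geom. \textbf{25} (1987).

\bibitem[Gal88]{Gal} S.~Gallot, \emph{Isoperimetric inequalities based on integral norms of Ricci curvature}, Ast\'erisque \textbf{157--158} (1988).

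\bibitem[Gro81]{Gro} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981).

\bibitem[GP88]{GP} K.~Grove and P.~Petersen, \emph{Bounding homotopy types by geometry}, Ann. of Math. \textbf{128} (1988).

\bibitem[GPW90]{GPW} K.~Grove, P.~Petersen and J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. \textbf{99} (1990); erratum \textbf{104} (1991).

\bibitem[GS77]{GS} K.~Grove and K.~Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. \textbf{106} (1977).

\bibitem[Kap02]{Kap} V.~Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[Ket21]{Ket} C.~Ketterer, \emph{Stability of metric measure spaces with integral Ricci curvature bounds}, J. Funct. Anal. \textbf{281} (2021).

\bibitem[KS77]{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton Univ. Press, 1977.

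\bibitem[LN22]{LN} A.~Lytchak and K.~Nagano, \emph{Topological regularity of spaces with an upper curvature bound}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[LS23]{LS} A.~Lytchak and S.~Stadler, \emph{Ricci curvature in dimension 2}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[Per91]{Per1} G.~Perelman, \emph{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem[Per94]{Per2} G.~Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. \textbf{5} (1994).

\bibitem[Pet90]{Pet} P.~Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. \textbf{31} (1990).

\bibitem[PSW97]{PSW} P.~Petersen, S.~Shteingold and G.~Wei, \emph{Comparison geometry with integral curvature bounds}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[PW97]{PW} P.~Petersen and G.~Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. \textbf{7} (1997).

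\bibitem[SY89]{SY} J.-P. Sha and D.-G. Yang, \emph{Examples of manifolds of positive Ricci curvature}, J. Differential Geom. \textbf{29} (1989).

\bibitem[SY00]{ShY} T.~Shioya and T.~Yamaguchi, \emph{Collapsing three-manifolds under a lower curvature bound}, J. Differential Geom. \textbf{56} (2000).

\bibitem[TZ16]{TZ} G.~Tian and Z.~Zhang, \emph{Regularity of K\"ahler-Ricci flows on Fano manifolds}, Acta Math. \textbf{216} (2016).

\bibitem[Wei97]{Wei} G.~Wei, \emph{Ricci curvature and Betti numbers}, J. Geom. Anal. \textbf{7} (1997).

\bibitem[Wu97]{Wu} J.-Y. Wu, \emph{Topological regularity theorems for Alexandrov spaces}, J. Math. Soc. Japan \textbf{49} (1997).

\bibitem[Yam91]{Yam} T.~Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound}, Ann. of Math. \textbf{133} (1991).

\bibitem[Yan92]{Yang} D.~Yang, \emph{Convergence of Riemannian manifolds with integral bounds on curvature. I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992).

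\end{thebibliography}
\end{document}
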